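\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Spec}{Spec}

\title{Local rigidity, H\"older homeomorphisms, and the Arnold conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Arnold conjecture is known to fail for Hamiltonian homeomorphisms in dimensions four and higher. We prove that, on a closed symplectically aspherical manifold of dimension $2n$, it holds for every Hamiltonian homeomorphism that is Lipschitz, or merely H\"older with exponent greater than $\frac12$: such a map has at least $2n+1$ fixed points. No bounds are imposed on the approximating diffeomorphisms. The proof uses a notion of local rigidity, analogous to Usher's, for fixed points and their actions, and shows that an isolated H\"older fixed point carries at most one rigid action.
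\end{abstract}
\maketitle

\section{Introduction, definitions and persistence}\label{intro}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ which is symplectically aspherical, meaning that $\omega$ and $c_1$ vanish on $\pi_2(M)$. The Arnold conjecture says that a Hamiltonian diffeomorphism has at least as many fixed points as a smooth function must have critical points. For our $M$ this number is $2n+1$, and the conjecture is a theorem of Rudyak and Oprea \cite{RO}, following Conley and Zehnder \cite{CZ}, Floer \cite{F} and Hofer \cite{H}.

A \emph{Hamiltonian homeomorphism} is a homeomorphism that is a uniform limit of Hamiltonian diffeomorphisms. On surfaces these still satisfy the conjecture \cite{Ma}. In higher dimensions Buhovsky, Humili\`ere and Seyfaddini \cite{BHS1} constructed examples with a single fixed point. They later showed that a Hamiltonian homeomorphism with finitely many fixed points still has at least as many distinct spectral invariants as the cup-length predicts (\cite{BHS2}; see also \cite{BHS3}, \cite{K}). So what goes wrong is that one fixed point can account for several actions. This leaves the question of how much regularity the conjecture needs. To our knowledge the question has been open even for Lipschitz maps.

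We prove in Theorem \ref{oneaction} that an isolated fixed point accounts for at most one action if the homeomorphism is H\"older near that point with exponent $\alpha>\frac12$. Corollary \ref{arnold} deduces that \emph{every Hamiltonian homeomorphism of $M$ of class $C^{0,\alpha}$, $\alpha>\frac12$, has at least $2n+1$ fixed points}. The hypothesis concerns only the limit. The approximating diffeomorphisms need not be uniformly H\"older, and their actions may oscillate wildly near a fixed point. (Compare the strongly exact homeomorphisms of \cite{CT}, for which convergence of the action functions is part of the definition.)

The method has a parallel in Usher's note \cite{U}. There a point of a subset is called locally rigid if each of its neighborhoods needs a positive amount of energy to be moved off the subset by locally supported Hamiltonians. Such a condition involves no derivatives, so it survives $C^0$ limits. It is then used to rule out deformations that can be cut off at negligible cost. Our argument is similar in outline, with the subset replaced by a cluster of fixed points together with an action value. The deformation is a dilation by $e^s$ about the fixed point. It would pull two different rigid actions apart by an amount proportional to $s$, but we will cut it off at a cost that is an arbitrarily small multiple of $s$. The cost is estimated in Proposition \ref{doubling}, a reverse triangle inequality for spectral invariants whose error is \emph{quadratic} in the $C^0$ distance. That is the source of the exponent $\frac12$, and its proof in Section \ref{specsec} is a second application of local rigidity.

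We now fix notation. Let $X$ be one of $M$, $M^2$, $M^4$. Choose a compatible almost complex structure $J_0$ on $M$, standard in Darboux balls around the finitely many fixed points that will be under discussion. Give $X$ the product structure and the associated distance $d$. A Hamiltonian $H\co[0,1]\times X\to\R$ has vector field given by $\omega(\cdot,X_{H_t})=dH_t$ and flow $\phi_H^t$. A fixed point of $\phi_H^1$ with contractible orbit has action $\int H\,dt-\int_D\omega$, where $D$ is a disk bounding the orbit. Write $\Spec(H;U)$ for the set of actions of such points in $U\subset X$. For $H$ nondegenerate, $CF(H)$ is the Floer complex of contractible orbits over $\Q$. Its differential lowers action. For an interval $I$, $HF^I(H)$ is the homology of the subquotient spanned by the orbits with action in $I$. Moving the endpoints of $I$ to the right induces maps which we call \emph{natural}.

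\begin{dfn}
Let $0<r\leq 1$. An open set $U\subset X$ is \textbf{$r$-isolating} for a homeomorphism $\psi$ if $d(\psi(y),y)>r$ whenever $d(y,\partial U)\leq r$. It is $r$-isolating for $H$ if it is so for $\phi_H^1$.
\end{dfn}

This is a $C^0$-open condition on $\psi$. It gives an energy barrier in the spirit of the crossing energy theorem of Ginzburg and G\"urel \cite{GG}. We need the barrier to be independent of the Hamiltonian, and we arrange this by running Hamiltonians very quickly.

Given a compact family of Hamiltonians, let $\Lambda$ bound the Lipschitz constants of all the maps $\phi_H^1(\phi_H^t)^{-1}$, and choose $\tau\leq\frac14$ with $\Lambda\sqrt{2\tau}\leq1$. Reparametrize time so that the Hamiltonians are periodic and vanish outside $[-\tau,\tau]\subset\R/\Z$. This changes neither time-one maps nor actions, and at time $\frac12$ each orbit sits at its fixed point. We use almost complex structures that are close to $J_0$, and equal to it for $t\notin[-\tau,\tau]$. Perturbations in the remaining strip suffice for transversality \cite{FHS}.

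\begin{lemma}\label{cross}
There is $\kappa>0$, depending only on $(M,\omega,J_0)$, with the following property. Suppose that $U$ is $r$-isolating for every member of the family. If $u\co\R\times\R/\Z\to X$ solves a Floer or continuation equation with Hamiltonians in the family and has energy at most $\hbar:=\kappa r^2$, then the curve $s\mapsto u(s,\frac12)$ does not meet $\partial U$.
\end{lemma}

\begin{proof}
Let $E$ be the energy. The map $u$ is $J_0$-holomorphic on $\R\times[\frac14,\frac34]$. So for small $\kappa$ the mean value inequality \cite[Lemma 4.3.1]{MS} gives $|\partial_su(s,\frac12)|\leq C\sqrt E\leq r/2$ for all $s$. Suppose that $u(s_0,\frac12)\in\partial U$. Choose $s\in[s_0,s_0+1]$ with $\int|\partial_su(s,t)|^2dt\leq E$. The loop $x=u(s,\cdot)$ has $d(x(\frac12),\partial U)\leq r/2$, and for some member $H$ of the family it has $\|\dot x-X_H(x)\|_{L^2}\leq\ep:=2\sqrt E$.

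Thus the part of $x$ outside $[-\tau,\tau]$ has length at most $\ep$. Moreover the point $y=x(-\tau)$ obeys
\[ d(\phi_H^1(y),x(\tau))\leq\Lambda\int_{-\tau}^{\tau}|\dot x-X_H(x)|\,dt\leq\ep. \]
Hence $d(y,\partial U)\leq r/2+\ep$ and $d(\phi_H^1(y),y)\leq2\ep$. For small $\kappa$ this contradicts isolation.
\end{proof}

It follows that, when $I$ has length at most $\hbar$, the fixed points in $U$ span a direct summand of the complex defining $HF^I(H)$. Denote its homology by $HF^I(H;U)$. The natural maps respect this splitting.

So do continuation maps. Define the \emph{cost} of a smooth family $\{H^\nu\}_{0\leq\nu\leq1}$ to be $\int_0^1\int_0^1\max_X|\partial_\nu H^\nu_t|\,dt\,d\nu$. Suppose that $U$ is $r$-isolating for each $H^\nu$, that $H^0$ and $H^1$ are nondegenerate, and that $\eta$ exceeds the cost. Every cylinder that enters the usual continuation maps and chain homotopy between the windows $I$, $I+\eta$, $I+2\eta$ has energy at most the length of $I$. By Lemma \ref{cross} we obtain maps
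\begin{equation}\label{cont} HF^I(H^0;U)\to HF^{I+\eta}(H^1;U)\to HF^{I+2\eta}(H^0;U) \end{equation}
which commute with natural maps and whose composition is the natural map. Cutting a family into short pieces gives the usual \emph{invariance principle}: the groups $HF^I(H^\nu;U)$ and the natural maps between them stay the same as long as the endpoints of the intervals move continuously and avoid $\Spec(H^\nu;U)$. The same argument shows that they do not depend on $\tau$ or on the perturbations.

\begin{dfn}\label{rigdfn}
Let $H$ be nondegenerate, let $U$ be $r$-isolating for $H$, and let $0<h\leq\hbar/4$. A number $\sigma$ is \textbf{$h$-rigid for $H$ in $U$} if the natural map
\begin{equation}\label{rigmap} HF^{(\sigma-h,\sigma]}(H;U)\to HF^{[\sigma,\sigma+h)}(H;U) \end{equation}
is nonzero.
\end{dfn}

Such a number belongs to $\Spec(H;U)$, and it remains rigid when $h$ is decreased. Part (i) of the next proposition is the counterpart of local rigidity in \cite{U}: a rigid action cannot be removed from $U$ cheaply.

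\begin{prop}\label{basic} Let $H$, $r$, $h$ be as in Definition \ref{rigdfn}.
\begin{itemize}
\item[(i)] Let $\sigma$ be $h$-rigid for $H=H^0$ in $U$. Let $\{H^\nu\}$ be a family of cost $\eta<h/2$ throughout which $U$ is $r$-isolating. Then $\Spec(H^1;U)$ meets $[\sigma-\eta,\sigma+\eta]$.
\item[(ii)] Let $U_1,\ldots,U_m$ be disjoint $r$-isolating sets containing all fixed points of $\phi_H^1$. Then $\sigma$ is $h$-rigid in some $U_i$ if and only if it is an endpoint of a bar of length at least $h$ in the barcode of $H$.
\item[(iii)] If $\sigma$ is $h$-rigid for $H$ in $U$ and $\sigma'$ is $h$-rigid for $H'$ in $U'$, then $\sigma+\sigma'$ is $h$-rigid for $H\oplus H'$ in $U\times U'$. If $U$ is also $r$-isolating for $\bar H_t=-H_{1-t}$, then $-\sigma$ is $h$-rigid for $\bar H$ in $U$.
\end{itemize}
\end{prop}

\begin{proof}
In (i), a limiting argument lets us assume that $H^1$ is nondegenerate and that $\eta$ slightly exceeds the cost. Taking $I=[\sigma-2\eta,\sigma]$ in (\ref{cont}), we see that (\ref{rigmap}) factors through $HF^{[\sigma-\eta,\sigma+\eta]}(H^1;U)$. So this group is nonzero.

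For (ii), the direct sum of the maps (\ref{rigmap}) over the $U_i$ is the natural map $HF^{(\sigma-h,\sigma]}(H)\to HF^{[\sigma,\sigma+h)}(H)$. Split the filtered complex into the elementary complexes corresponding to its bars. One of these contributes to the map exactly when it has a generator of action $\sigma$ and no other generator with action in $(\sigma-h,\sigma+h)$.

For (iii), recall that terms of the differential between $U$ and its complement lower the action by more than $\hbar$. So $\sigma$ is $h$-rigid in $U$ if and only if there are a chain $z$ and a cochain $w$, both supported on generators in $U$, with $w(z)\neq0$ and with
\[ z,\qquad \partial z,\qquad w,\qquad w\circ\partial \]
supported respectively in actions $\leq\sigma$, $\leq\sigma-h$, $\geq\sigma$, $\geq\sigma+h$. We have $CF(H\oplus H')=CF(H)\otimes CF(H')$, and the pair $z\otimes z'$, $w\otimes w'$ has these properties for $\sigma+\sigma'$. The complex $CF(\bar H)$ is dual to $CF(H)$ with the actions negated, and there $z$ and $w$ exchange roles.
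\end{proof}

\section{Local rigidity and H\"older fixed points}

Let $\phi$ be a Hamiltonian homeomorphism of $M$. Choose Hamiltonians $H_k$ whose time-one maps $\psi_k$ converge uniformly to $\phi$ and have only nondegenerate fixed points. Then also $\psi_k^{-1}\to\phi^{-1}$ uniformly. If $\partial U$ contains no fixed point of $\phi$, there is a single $r>0$ such that $U$ is $r$-isolating for $\psi_k^{\pm1}$ for all large $k$.

\begin{theorem}\label{oneaction}
Let $p$ be a fixed point of $\phi$ near which $\phi$ is H\"older with exponent $\alpha>\frac12$. Let $U$ be an open neighborhood of $p$ whose closure contains no other fixed point. If $\sigma_k$ and $\sigma_k'$ are $h$-rigid for $H_k$ in $U$, with $h>0$ independent of $k$, then $\sigma_k-\sigma_k'\to0$.
\end{theorem}

\begin{cor}\label{arnold}
Let $(M,\omega)$ be closed, connected and symplectically aspherical, of dimension $2n$. If a Hamiltonian homeomorphism of $M$ is H\"older with exponent greater than $\frac12$ near each of its fixed points, then it has at least $2n+1$ fixed points.
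\end{cor}

\begin{proof}[Proof of Corollary \ref{arnold}, assuming Theorem \ref{oneaction}]
We may assume that there are finitely many fixed points $p_1,\ldots,p_m$. Surround them by balls $U_i$ with disjoint closures. For a fixed $r$ and all large $k$, these are $r$-isolating for $H_k$ and contain all fixed points of $\psi_k$. Put $h=\hbar/4$. We will find $2n+1$ numbers, at mutual distances at least $\hbar$, each of which is $h$-rigid for $H_k$ in some $U_i$. If $m\leq2n$, two of them share a ball, and along a subsequence this contradicts Theorem \ref{oneaction}.

The numbers come from the Berstein--\v{S}varc class (compare \cite{DR}, \cite{RO}). Let $\pi=\pi_1(M)$, let $\mathcal I\subset\Q[\pi]$ be the augmentation ideal, and let $L_j=\mathcal I^{\otimes j}$ with the diagonal action. There are exact sequences
\[ 0\to L_{j+1}\to\Q[\pi]\otimes L_j\to L_j\to0. \]
Put $a_0=[M]$, and let $a_{j+1}\in H_{2n-j-1}(M;L_{j+1})$ be the image of $a_j$ under the connecting map. Since $\omega$ vanishes on $\pi_2(M)$, its class is pulled back from $B\pi$, so $[M]$ has nonzero image in $H_{2n}(\pi;\Q)$. The middle modules are free, so the connecting maps in the homology of $\pi$ are injective in positive degrees. Hence $a_0,\ldots,a_{2n}$ are all nonzero.

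Fix a lift of each $U_i$ to the universal cover. For each Floer cylinder $u$ of $H_k$, the curve $u(\cdot,\frac12)$ then determines an element $g_u\in\pi$. Weighting $u$ by $g_u$ turns $CF(H_k)\otimes L$ into a complex that computes $H_*(M;L)$, naturally in the module $L$ and compatibly with connecting maps (see \emph{e.g.} \cite{OP}). By Lemma \ref{cross}, $g_u=1$ whenever $u$ has energy at most $\hbar$.

Let $c_j$ be the least action level of a cycle representing $a_j$, and let $z=\sum_x x\otimes v_x$ attain it. The class $a_{j+1}$ is represented by the boundary of $\sum_x x\otimes(1\otimes v_x)$. Because $\partial z=0$, this boundary equals
\[ \sum_{u\co x\to y}\pm\, y\otimes\bigl((g_u-1)\otimes g_uv_x\bigr). \]
Only cylinders of energy greater than $\hbar$ contribute, so $c_{j+1}\leq c_j-\hbar$.

Finally, by minimality $z$ is nonzero in the homology of the window $[c_j,\infty)$. So the natural map from the window $(c_j-h,c_j]$ to the window $[c_j,c_j+h)$ is nonzero with coefficients in $L_j$. In such short windows all $g_u$ are trivial, and this map is the direct sum over $i$ of the maps (\ref{rigmap}) for $U_i$, tensored with $L_j$. Thus $c_j$ is $h$-rigid in some $U_i$.
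\end{proof}

The proof of Theorem \ref{oneaction} measures energy with the spectral invariant $c(H)$ of the fundamental class. We recall its properties from \cite{Sc}. It lies in the closed, nowhere dense set $\Spec(H;X)$, and for nondegenerate $H$ it is the endpoint of an infinite bar. It equals $\max H$ for $C^2$-small autonomous $H$. It obeys $c(H)-c(H')\leq\int_0^1\max(H_t-H_t')\,dt$. It is subadditive under composition and invariant under conjugation by Hamiltonian diffeomorphisms. It depends only on $\phi_H^1$ and the mean value of $H$. The spectral norm of $\phi_H^1$ is $\gamma(\phi_H^1)=c(H)+c(\bar H)$. We also use the following two theorems.

\begin{lemma}\label{cited} Let $X$ be closed, connected and symplectically aspherical.
\begin{itemize}
\item[(i)] (\cite{BHS2}) The spectral norm is $C^0$-continuous on $\Ham(X)$.
\item[(ii)] (\cite{KS}) After a translation of one of them, the barcodes of $H$ and $H'$ are at bottleneck distance at most $\gamma(\phi_{H'}^1(\phi_H^1)^{-1})$.
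\end{itemize}
\end{lemma}

Let $B\subset X$ be a displaceable Darboux ball and $\lambda$ the radial primitive of $\omega$ on it. Elements $G\in\Ham(B)$ will always be generated by Hamiltonians with compact support in $B$. The mean value is then determined by the Calabi invariant, so $c(G)$ is well defined. The action of a fixed point of $G$ is the value there of the compactly supported function $S_G$ with $dS_G=\lambda-G^*\lambda$, and $S_{GG'}=S_G\circ G'+S_{G'}$. Writing $\|G\|$ for the infimum of $\int_0^1\max|H_t|\,dt$ over generating Hamiltonians, we have
\begin{equation}\label{pos} 0\leq c(G)\leq\|G\|. \end{equation}
For the first inequality, compose an isotopy in $B$ with a map displacing $B$. The spectrum, and hence $c$, stays constant, and subadditivity gives $c(G)\geq0$.

Let $B'\subset B$ be a smaller ball. Call an embedding $f\co B'\to B$ \emph{admissible with factor $a$} if $f^*\omega=a\omega$ and $f$ is isotopic to the inclusion through embeddings that multiply $\omega$ by positive constants. For $G\in\Ham(B')$ generated by $H$, let $G^f=fGf^{-1}$, which is generated by $aH\circ f^{-1}$. Its spectrum is $a$ times that of $G$. So continuity along the isotopy gives
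\begin{equation}\label{conf} c(G^f)=a\,c(G). \end{equation}

A map in $\Ham(B)$ that moves points by at most $\delta$ has $c(G)=O(\delta)$ (\cite{V}, \cite{Se}). Here is the second order statement that we need. It is proved in Section \ref{specsec}.

\begin{prop}\label{doubling}
Let $B=B(4r_0)\subset M^2$ be a displaceable Darboux ball of radius $4r_0$ on which $J_0$ is standard. There is $C>0$ such that the following holds for all sufficiently small $\delta$. Let $G\in\Ham(B(r_0/4))$ have $c(G)<r_0^2/2$, and let $f_1,f_2\co B(3r_0)\to B$ be admissible with factors in $[1,\frac32]$. If $G$, $f_1$ and $f_2$ move every point by at most $\delta$, then
\[ c(G^{f_1}G^{f_2})\geq2c(G)-C\delta^2. \]
\end{prop}

We will need to cut off a $C^0$-small symplectic embedding $g$ while keeping it $C^0$-small. This becomes easy once $g$ is replaced by $g\times g^{-1}$, which is a commutator with the map exchanging the factors. We learned this device from \cite{BHS2}.

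Fix a smooth $\chi\co[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. Given $x\in\R^{2N}$ and $\rho>0$, let $R_\rho^t$ be the flow on $\R^{2N}\times\R^{2N}$ of
\[ q_\rho(y,y')=\frac\pi4|y-y'|^2\,\chi\left(\frac{|y-x|^2+|y'-x|^2}{\rho^2}\right). \]
The two factors of $q_\rho$ Poisson commute, and $R^1_\rho(y,y')=(y',y)$ on the ball of radius $\rho$ about $(x,x)$. By scaling, $|q_\rho|\leq C\rho^2$, and the maps $R_\rho^t$ with $|t|\leq1$ have Lipschitz constants independent of $\rho$.

Let $g$ be a symplectic embedding of the ball of radius $4\rho$ about $x$ that moves points by at most $\delta\leq\rho/10$. With $\hat g=g\times\mathrm{id}$, put
\[ D_\rho^t(g)=(\hat gR_\rho^t\hat g^{-1})\circ R_\rho^{-t},\qquad D_\rho(g)=D_\rho^1(g). \]
The map in parentheses is the flow of $q_\rho\circ\hat g^{-1}$, extended by zero.

\begin{lemma}\label{cutoff}
For $0\leq t\leq1$, the map $D_\rho^t(g)$ is supported in the ball of radius $3\rho$ about $(x,x)$ and moves points by at most $C\delta$, where $C$ depends only on $N$. On the ball of radius $\rho/2$,
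\[ D_\rho(g)=g\times g^{-1}\qquad\mbox{and}\qquad S_{D_\rho(g)}(y,y')=T(y)-T(g^{-1}y'), \]
where $T$ is any function with $dT=\lambda-g^*\lambda$.
\end{lemma}

\begin{proof}
By a degree argument the image of $g$ contains the ball of radius $3\rho$ about $x$. The first sentence now follows from the Lipschitz bound on $R_\rho^t$. The first formula holds because $R=R_\rho^1$ exchanges the factors on the ball of radius $\rho$. On that ball $S_R$ is constant, and so equals its value $0$ at the center. With $\hat T(y,y')=T(y)$ we have
\[ S_{\hat gR\hat g^{-1}}=(\hat T\circ R+S_R-\hat T)\circ\hat g^{-1}, \]
since both sides have compact support and the same differential. This gives the second formula.
\end{proof}

Now return to the setting of Theorem \ref{oneaction}, where we may assume $\alpha\leq1$. Work in a Darboux ball $W$ centered at $p=0$, and write $\mu_s(y)=e^sy$, both on $\R^{2n}$ and on $\R^{4n}$. Choose a smaller concentric ball $W'$ on which $\phi$ is H\"older, with $\phi(\overline{W'})\subset\frac12W$. Choose $r_0$ so that $\phi^{-1}$ maps the closed ball of radius $4r_0$ into $W'$, and so that the ball $B=B(4r_0)\subset W\times W$ is displaceable in $M^2$. For large $k$ and small $s\geq0$, write $\psi=\psi_k$ and define
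\[ g_s=\mu_s\psi\mu_s^{-1}\psi^{-1}. \]
This is a symplectic embedding of the ball of radius $4r_0$. If $y=\psi(x)$ then $g_s(y)-y=e^s\psi(e^{-s}x)-\psi(x)$. So there is a constant $L$, independent of $k$ and $s$, such that
\begin{equation}\label{holder} |g_s(y)-y|\leq\tfrac12L\bigl(s^\alpha+d_{C^0}(\psi_k,\phi)\bigr). \end{equation}
This is the only place where the H\"older hypothesis is used.

Given a small $s_0>0$, set
\[ s_j=2^{-j}s_0,\qquad\delta_j=Ls_j^\alpha,\qquad\rho=20\delta_0,\qquad G_s=D_\rho(g_s), \]
with $D_\rho$ centered at the origin. For each $j$, once $k$ is large, $g_s$ moves points by at most $\delta_j$ for all $s\leq s_j$.

\begin{lemma}\label{cheap}
Let $\ep>0$. If $s_0$ is small enough, then for each $j\geq0$ we have $\gamma(G_{s_j})\leq\ep s_j$ for all sufficiently large $k$.
\end{lemma}

\begin{proof}
Constants $C$ will be independent of $k$, $j$ and $s_0$. Let $j\geq1$, and abbreviate $s=s_j$, $\mu=\mu_s$, $G=G_s$. We compare $G_{2s}$ with two copies of $G$. On the ball of radius $3r_0$ we have $g_{2s}=g'g_s$, where $g'=\mu g_s\mu^{-1}$. Hence, with $\rho'=e^{-s}\rho$,
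\[ G_{2s}=G^{\hat g'}D_\rho(g')=G^{\hat g'}\bigl(D_{\rho'}(g_s)\bigr)^\mu. \]
The functions $q_\rho$ and $q_{\rho'}$ commute, so $R^1_{\rho'}=\theta R^1_\rho$, where $\theta$ is the time-one map of $w=q_{\rho'}-q_\rho$. Therefore
\[ D_{\rho'}(g_s)=\theta^{\hat g_s}G\theta^{-1}=EG,\qquad E=\theta^{\hat g_s}(G\theta G^{-1})^{-1}. \]
Since $|dw|\leq Cs$, we have
\[ \|E\|\leq\sup|w\circ\hat g_s^{-1}-w\circ G^{-1}|\leq Cs\delta_j\leq C\delta_j^2. \]

Thus $G_{2s}=G^{\hat g'}E^\mu G^\mu$, and so $\gamma(G_{2s})\geq\gamma(G^{\hat g'}G^\mu)-C\delta_j^2$. The embeddings $\hat g'$ and $\mu$ are admissible, as one sees by decreasing $s$ to $0$. They and $G$ move points by at most $C\delta_j$. Also $G\in\Ham(B(3\rho))$ and $\|G\|\leq C\rho^2$. So for small $s_0$ we may apply Proposition \ref{doubling} to $G$, and to $G^{-1}$ with the embeddings in the opposite order. Adding the results gives $\gamma(G_{2s})\geq2\gamma(G_s)-C\delta_j^2$, that is,
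\[ \frac{\gamma(G_{s_j})}{s_j}\leq\frac{\gamma(G_{s_{j-1}})}{s_{j-1}}+Cs_j^{2\alpha-1}. \]
At the first step, $\gamma(G_{s_0})/s_0\leq C\rho^2/s_0\leq Cs_0^{2\alpha-1}$. Since $2\alpha>1$, summing the geometric series gives $\gamma(G_{s_j})/s_j\leq Cs_0^{2\alpha-1}$. This is at most $\ep$ for small $s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oneaction}]
Suppose that $|\sigma_k-\sigma_k'|\geq\Delta>0$ along a subsequence. We suppress $k$ where possible, writing
\[ \sigma=\sigma_k-\sigma_k',\qquad F^0=H_k\oplus\bar H_k,\qquad\Psi=\psi\times\psi^{-1},\qquad V=U\times U. \]
Choose $r$ so that $U$ is $2r$-isolating for $\psi_k^{\pm1}$ for all large $k$, and decrease $h$ so that $h\leq\kappa r^2/4$. By Proposition \ref{basic}(iii), $\sigma$ is $h$-rigid for $F^0$ in $V$.

By Lemma \ref{cited}, the barcodes of the Hamiltonians $H_k\oplus\bar H_k$ form a Cauchy sequence modulo translation. So there is $N$, independent of $k$, such that the bars of $F^0$ of length at least $h/4$ have at most $N$ finite endpoints. We will produce $N+1$ of them.

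Apply Lemma \ref{cheap} with $\ep=\Delta/10$, taking $s_0$ small enough that $\overline{B(3\rho)}\subset V$. Let $F^s$ be the Hamiltonian obtained by composing the isotopy $D_\rho^t(g_s)$ with that of $F^0$. Its time-one map is $\Psi_s=G_s\Psi$. We claim that if $j_0$ is large, and then $k$ is large, the following hold for $0\leq s\leq s_{j_0}$: the set $V$ is $r$-isolating for $F^s$, the Hamiltonian $F^s$ is nondegenerate, and
\begin{equation}\label{scaled} \Spec(F^s;V)\subset e^{2s}\Spec(F^0;V). \end{equation}

Isolation holds because $\Psi_s$ is within $C\delta_{j_0}$ of $\Psi$. Near a fixed point outside $V$, the map $\Psi_s$ agrees with $\Psi$. A fixed point in $V$ is almost fixed by $\phi\times\phi^{-1}$, so it is as close to the origin as we like when $j_0$ and $k$ are large. Near the origin, Lemma \ref{cutoff} gives
\[ \Psi_s=\psi_{(s)}\times\psi\psi_{(s)}^{-1}\psi^{-1},\qquad\mbox{where }\psi_{(s)}=g_s\psi=\mu_s\psi\mu_s^{-1}. \]
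So the fixed points in $V$ are nondegenerate. They have the form $(y,\psi(y'))$, where $\mu_s^{-1}y$ and $\mu_s^{-1}y'$ are fixed points of $\psi$ in $U$.

It remains to compute their actions. For large $k$ the fixed points of $\psi$ in $U$ lie in $W'$, and $\psi(W')\subset W$, so their orbits are freely homotopic. They are contractible because $\Spec(H_k;U)$ is nonempty. Closing up the trajectory of a point of $W'$ by radial segments in $W$ extends the action to a function $S$ on $W'$ with $dS=\lambda-\psi^*\lambda$. Let $dT=\lambda-g_s^*\lambda$. By Lemma \ref{cutoff}, the action of $(y,\psi(y'))$ for $F^s$ is
\[ \bigl(T(\psi y)-T(\psi y')\bigr)+\bigl(S(y)-S(y')\bigr). \]
On a ball about the origin, $T\circ\psi+S$ and $e^{2s}S\circ\mu_s^{-1}$ are both primitives of $\lambda-\psi_{(s)}^*\lambda$, so they differ by a constant. The action is therefore $e^{2s}\bigl(S(\mu_s^{-1}y)-S(\mu_s^{-1}y')\bigr)$. This proves (\ref{scaled}).

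Next choose numbers $a<a'<\sigma<b<b'$ outside $\Spec(F^0;V)$, with $\sigma-a$ and $b'-\sigma$ in $(h/2,h)$, such that $\sigma$ is the only point of $\Spec(F^0;V)$ in $[a',b]$. The natural map $HF^{(a,b)}(F^0;V)\to HF^{(a',b')}(F^0;V)$ is nonzero, since (\ref{rigmap}) factors through it. By (\ref{scaled}) and the invariance principle, it stays nonzero when $F^0$ is replaced by $F^s$ and all four endpoints are multiplied by $e^{2s}$. Hence $e^{2s}\sigma$ is $(h/2)$-rigid for $F^s$ in $V$. By Proposition \ref{basic}(ii), applied to $V$ and the complement of its closure, it is an endpoint of a bar of $F^s$ of length at least $h/2$.

By Lemma \ref{cited}(ii), the barcodes of $F^s$ and $F^0$ are within $\gamma(G_s)$ of each other after a translation. By subadditivity and (\ref{pos}), the largest endpoints $c(F^s)$ and $c(F^0)$ of their infinite bars differ by at most $\gamma(G_s)$. So the translation has size at most $2\gamma(G_s)$, and the barcodes themselves are within $3\gamma(G_s)$.

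Take $j_0$ so large that also $6\ep s_{j_0}<h/4$, and $k$ so large that Lemma \ref{cheap} applies for $j_0\leq j\leq j_0+N$. For each such $j$, some bar of $F^0$ of length at least $h/4$ has an endpoint within $3\ep s_j$ of $e^{2s_j}\sigma$. For $j<j'$,
\[ |e^{2s_j}\sigma-e^{2s_{j'}}\sigma|\geq2(s_j-s_{j'})\Delta\geq s_j\Delta>6\ep s_j. \]
So these $N+1$ endpoints are distinct, contrary to the choice of $N$.
\end{proof}

\section{Local rigidity and the spectral invariant}\label{specsec}

It remains to prove Proposition \ref{doubling}. The point is that, for a map $G$ moving points by at most $\delta$, the number $c(G)$ can be detected at a single point up to an error $O(\delta^2)$. The quantity that detects it is a version of the graph selector of Chaperon and Sikorav.

Fix a smooth $\beta\co[0,\infty)\to[0,\infty)$ with $\beta'=-1$ on $[0,r_0^2/2]$, with $-1\leq\beta'<0$ on $[0,r_0^2)$, and with $\beta=0$ on $[r_0^2,\infty)$. Then $\beta_0:=\beta(0)\geq r_0^2/2$. For $x\in B(r_0/2)$ put
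\[ b_x(y)=\beta\bigl(\tfrac12|y-x|^2\bigr),\qquad\tilde b_x(y)=\beta\bigl(|y-x|^2\bigr), \]
and let $\Phi_x$ be the time-one map of $b_x$. On the ball of radius $r_0$ about $x$, this is rotation through angle $1$. The Hamiltonians $ab_x$ and $a\tilde b_x$ with $0<a\leq3$ rotate through angles less than $2\pi$, so their spectra are $\{0,a\beta_0\}$. By continuity from small $a$,
\begin{equation}\label{bump} c(\Phi_x)=\beta_0,\qquad c(a\tilde b_x)=a\beta_0\quad(0<a\leq3). \end{equation}

\begin{lemma}\label{localize}
There is $C>0$ such that, for $\delta$ and $G$ as in Proposition \ref{doubling}, either $c(G)\leq C\delta^2$ or there is $x\in B(r_0/2)$ with
\[ c(G^{-1}\Phi_x)\leq\beta_0-c(G)+C\delta^2. \]
\end{lemma}

\begin{proof}
We will apply Proposition \ref{basic} to two Hamiltonians that may be degenerate. To be precise, one applies it to nondegenerate perturbations and lets these tend to zero in $C^\infty$. The conclusions pass to the limit, since only finitely many sets are involved, isolation is an open condition, and limits of orbits are orbits.

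We first break the fixed points of $G$ into small clusters. Let $\ell=K\delta$, where the large constant $K$ will be chosen below, and then take $\delta$ small. Let $m$ be the function $\frac14\ell^2\sum_{i=1}^{4n}\cos(y_i/\ell)$, multiplied by a fixed cutoff that equals $1$ on $B(r_0)$ and is supported in $B(2r_0)$. Let $\Theta$ be its time-one map. Then $|m|=O(\ell^2)$ and $|dm|=O(\ell)$. On $B(r_0)$ the critical points of $m$ are the points of the lattice $\Gamma=\pi\ell\Z^{4n}$, the field $X_m$ is $\frac14$-Lipschitz, and $|X_m(y)|\geq\frac1{2\pi}d(y,\Gamma)$. Hence
\begin{equation}\label{moves}
\begin{aligned}
|\Theta(y)-y|&\geq\tfrac1{10}\,d(y,\Gamma)&&\mbox{for }y\in B(3r_0/4),\\
|\Phi_x(y)-y|&\geq\tfrac1{10}\,|y-x|&&\mbox{for }|y-x|\leq r_0.
\end{aligned}
\end{equation}

For $x\in\Gamma\cap B(r_0/2)$ let $U_x$ be the ball of radius $\ell$ about $x$, and let $U_\infty$ be the complement in $M^2$ of the closures of these balls. Put $r=\ell/40$ and $h=\kappa r^2/4$. For large $K$, (\ref{moves}) shows that all these sets are $r$-isolating for $G\Theta$. By Proposition \ref{basic}(ii), the number
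\[ \sigma=c(G\Theta)=c(G)+O(\ell^2) \]
is $h$-rigid in one of them. By (\ref{moves}), a fixed point of $G\Theta$ in $U_\infty$ lies outside $B(r_0/3)$. Its orbit is then an orbit of $m$, of length $O(\ell)$, and its action is $O(\ell^2)$. So if $\sigma$ is rigid in $U_\infty$ the first alternative holds. Assume from now on that $\sigma$ is $h$-rigid in $U_x$.

Consider $\sigma'=c(G^{-1}\Phi_x)$. Subadditivity and (\ref{bump}) give $\sigma'\geq\beta_0-c(G)>0$. By (\ref{moves}), $U_x$ is $r$-isolating for $G^{-1}\Phi_x$, and it contains all fixed points of this map within distance $r_0$ of $x$. Farther away the isotopy of $G$ is trivial, so the remaining fixed points lie in $\{b_x=0\}$ and have action $0$. By Proposition \ref{basic}(ii), $\sigma'$ is $h$-rigid in $U_x$. By Proposition \ref{basic}(iii), $\sigma+\sigma'$ is $h$-rigid in $U_x\times U_x$ for
\[ P^0=G\Theta\times G^{-1}\Phi_x\in\Ham(M^4). \]

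We now cancel $G$ against $G^{-1}$ near $(x,x)$. Put $P^\nu=D_\rho^\nu(G^{-1})\circ P^0$, where $D^\nu_\rho$ is centered at $(x,x)$ and $\rho=K'\delta$ with $K'\geq10$. We generate $P^\nu$ by following the Hamiltonian of $P^0$ with $-\nu q_\rho$ and then with $\nu q_\rho\circ(G\times\mathrm{id})$. This family has cost $\eta\leq C_0\rho^2$. By Lemma \ref{cutoff}, each $P^\nu$ is within $C_1\delta$ of both $P^0$ and $\Theta\times\Phi_x$. Here $C_0$ and $C_1$ do not depend on $K$ or $K'$.

Choose $K'>22C_1$. Then choose $K$ so large that $C_1\delta<\ell/40$ and $\eta<h/2$. This is possible because $h$ is a fixed multiple of $K^2\delta^2$. By (\ref{moves}), $U_x\times U_x$ is $r$-isolating for every $P^\nu$. So Proposition \ref{basic}(i) provides a fixed point $z\in U_x\times U_x$ of $P^1$ with action within $\eta$ of $\sigma+\sigma'$.

By (\ref{moves}), $z$ is within $10C_1\delta$ of $(x,x)$. So $P^0(z)$ is within $11C_1\delta<\rho/2$ of $(x,x)$, where $D_\rho(G^{-1})=G^{-1}\times G$. Hence $z$ is fixed by $\Theta\times\Phi_x$, which forces $z=(x,x)$. Using Lemma \ref{cutoff} with $T=S_{G^{-1}}$, we find that its action is
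\[ \bigl(S_{G^{-1}}(Gx)-S_{G^{-1}}(x)\bigr)+\bigl(S_G(x)+m(x)\bigr)+\bigl(S_{G^{-1}}(x)+\beta_0\bigr). \]
Since $S_{G^{-1}}\circ G=-S_G$, this equals $m(x)+\beta_0$. Therefore $\sigma+\sigma'=\beta_0+O(\delta^2)$, which gives the second alternative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{doubling}]
If $c(G)\leq C\delta^2$, the inequality follows from (\ref{pos}). Otherwise let $x$ be as in Lemma \ref{localize}. Let $a_i$ be the factor of $f_i$, and put $G_i=G^{f_i}$ and $\Phi_i=\Phi_x^{f_i}$. By (\ref{conf}),
\[ c(G_i^{-1}\Phi_i)\leq a_i\bigl(\beta_0-c(G)+C\delta^2\bigr). \]
We have $(G_1G_2)(G_2^{-1}\Phi_2)(G_1^{-1}\Phi_1)=(G_1\Phi_2G_1^{-1})\Phi_1$. So subadditivity gives
\begin{equation}\label{last} c(G_1G_2)\geq c\bigl((G_1\Phi_2G_1^{-1})\Phi_1\bigr)-(a_1+a_2)\bigl(\beta_0-c(G)+C\delta^2\bigr). \end{equation}

The maps $\Phi_1$ and $G_1\Phi_2G_1^{-1}$ are generated by the nonnegative functions $a_1b_x\circ f_1^{-1}$ and $a_2b_x\circ f_2^{-1}G_1^{-1}$. On the support of $\tilde b_x$, the maps $f_1^{-1}$ and $f_2^{-1}G_1^{-1}$ are defined and move points by at most $4\delta$. If $|y'-y|\leq4\delta$, then $\frac12|y'-x|^2\leq|y-x|^2+16\delta^2$, and so $b_x(y')\geq\tilde b_x(y)-16\delta^2$. Thus the two generating functions are everywhere at least $a_1(\tilde b_x-16\delta^2)$ and $a_2(\tilde b_x-16\delta^2)$ respectively. By monotonicity and (\ref{bump}),
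\[ c\bigl((G_1\Phi_2G_1^{-1})\Phi_1\bigr)\geq(a_1+a_2)(\beta_0-16\delta^2). \]
Substitute this into (\ref{last}). Since $2\leq a_1+a_2\leq3$ and $c(G)\geq0$, we obtain $c(G_1G_2)\geq2c(G)-C\delta^2$, with a larger $C$.
\end{proof}

This completes the proofs of Theorem \ref{oneaction} and Corollary \ref{arnold}.

\begin{remark}
By Lemma \ref{cited}, a Hamiltonian homeomorphism $\phi$ has a barcode up to translation, namely the limit of the barcodes of the $H_k$. Suppose that $\phi$ is as in Corollary \ref{arnold} and has exactly $m$ fixed points. Then Proposition \ref{basic}(ii) and Theorem \ref{oneaction} show that its bars have at most $m$ distinct finite endpoints, just as for a diffeomorphism. Corollary \ref{arnold} also shows that, on aspherical manifolds, no variant of the construction in \cite{BHS1} can be H\"older with exponent greater than $\frac12$ near its fixed point.
\end{remark}

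\begin{remark}
The exponent $\frac12$ enters only through the convergence of $\sum_j\delta_j^2/s_j$ in Lemma \ref{cheap}. We do not know whether it is optimal, and we have not treated manifolds that are not symplectically aspherical.
\end{remark}

\end{document}
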